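\documentclass[english,12pt,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\bigO}{\mathrm{O}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\afont}{\mathbf{A}}
\newcommand{\efont}{\mathbf{E}}
\newcommand{\at}{\tilde{\mathbf{A}}}
\newcommand{\bt}{\widetilde{\mathbf{B}}}
\newcommand{\et}{\widetilde{\mathbf{E}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
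\newcommand{\lie}{\mathfrak{g}}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}

\title{Lifts of the field of norms are overconvergent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_\infty/K$ be a totally ramified, strictly arithmetically profinite Galois extension of a $p$-adic field. Suppose that the Galois action on its field of norms lifts to characteristic $0$, together with a Frobenius map. We prove that the lift becomes overconvergent after a change of variable. We also prove that the Galois group is a $p$-adic Lie group, and we attach to the lift a de Rham character whose weights we determine. This extends to all lifts a theorem of Berger on lifts of finite height.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Fix a finite extension $K$ of $\Qp$, whose residue field $k_K$ has $q$ elements. Let $K_\infty/K$ be an infinite Galois extension that is totally ramified and strictly arithmetically profinite. Its Galois group $\Gamma_K$, which we do not assume to be a Lie group, acts on the field of norms $\efont_K = k_K\dpar{\pi}$. Take a finite extension $E/\Qp$ with residue field $k_K$, and let $\afont_K$ be the $p$-adic completion of $\OO_E\dcroc{T}[1/T]$. A \emph{lift} consists of an $\OO_E$-linear action of $\Gamma_K$ on $\afont_K$ and a commuting $\OO_E$-linear endomorphism $\phi_q$, both given by substitutions, which reduce to the action on $\efont_K$ and to $x \mapsto x^q$. Each lift gives a theory of $(\phi,\Gamma)$-modules.

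Berger proved (theorem B of \cite{Ber14}) that if the lift has \emph{finite height}, meaning that $\phi_q(T) \in \OO_E\dcroc{T}$, then $\Gamma_K$ embeds in $\OO_E^\times$ by a character whose conjugates are de Rham with weights $\geq 0$. He suggested that something similar could be true in some cases when $\phi_q(T)$ is \emph{overconvergent}, that is, converges on some annulus $r \leq |T| < 1$, and he left the general case open. Our main result is that the general case and the overconvergent case are the same. By a \emph{variable} we mean an element of $\afont_K$ that lifts $\pi$.

\begin{enonce*}{Theorem A}
For every lift, there is a variable $T$ such that the series $\phi_q(T)$ and $g(T)$, for $g \in \Gamma_K$, all converge on one annulus $r \leq |T| < 1$.
\end{enonce*}

There is no assumption on $E$, on $\Gamma_K$ or on $p$. In contrast, $(\phi,\Gamma)$-modules over $\afont_K$ need not be overconvergent, already for Lubin-Tate extensions \cite{FX13}. Theorem A makes the Robba ring available for every lift, and we use it to prove a version of Berger's theorem with no condition on $\phi_q(T)$. The module of differentials $\afont_K \cdot dT$ gives rise to a character $\eta : G_K \to \OO_E^\times$ (lemma \ref{eta}). We give the cyclotomic character weight $1$.

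\begin{enonce*}{Theorem B}
For every lift, $\Gamma_K$ is a $p$-adic Lie group and all the conjugates of $\eta$ by $\Emb(E,\Qpbar)$ are de Rham. The character $\eta$ maps inertia into $\OO_F^\times$, for a subfield $F \subset E$ with $[F:\Qp] = \dim \Gamma_K$, and one of the following holds.
\begin{enumerate}
\item The weight of $\eta$ is $1$ at one embedding $\sigma_0$ of $F$ and $0$ at the others. An open subgroup of $\Gamma_K$ embeds in $\OO_F^\times$, by a character whose weight is $0$ at every $\sigma \neq \sigma_0$.
\item The Lie algebra of $\Gamma_K$ is $\mathfrak{sl}_1(D)$, where $D$ is the quaternion division algebra over a subfield $F_0$ with $[F:F_0]=3$. The weights of $\eta$ are $1,1,-1$ at the three embeddings of $F$ above one embedding of $F_0$, and $0$ at the others.
\end{enumerate}
\end{enonce*}

For the anticyclotomic extension, $\eta$ does not factor through $\Gamma_K$ (example \ref{anticyc}). We do not construct new lifts in this note, and we do not address the converse of theorem B.

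Lifts of finite height were studied further in \cite{CD15} and \cite{Ber16}, and Poyeton \cite{Poy22} showed, under an assumption on $E$, that they come from relative Lubin-Tate groups. For $\Zp$-extensions, he related overconvergent lifts to locally analytic vectors in \cite{Poy24}. Wei \cite{Wei26} has recently constructed an overconvergent lift for the anticyclotomic extension of $\mathbf{Q}_{p^2}$, with $p$ odd (contrary to a statement of \cite{Poy24}, see \S 1.4 of \cite{Wei26}). With no condition on $\phi_q(T)$, Yuan \cite{Yua26} proved that $\Qp(\mu_{p^\infty},p^{1/p^\infty})/\Qp$ has no lift for $p$ odd. This is a special case of theorem B.

We prove theorem A by successive approximations, as in the theorem of Cherbonnier and Colmez \cite{CC98}. Inverting the action of $\Gamma_K$ now costs a power of $p$. We use a formal group attached to the lift to show that this power is no larger than the one that divides the derivative of Frobenius, so that the loss is compensated.

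\section{Lifts and rings of periods}\label{ringsec}

We fix a lift and a uniformizer $\varpi$ of $E$, and let $\val_E(\varpi)=1$. We write $\phi=\phi_q$, $P=\phi(T)$, $P_n=\phi^n(T)$ and $F_g=g(T)$. Let $\et$ be the tilt of $\Cp$, with $\val(\pi)=1$, and let $\at = \OO_E \otimes_{W(k_K)} W(\et)$. By \S 3 of \cite{Ber14}, $\afont_K$ embeds in $\at$ compatibly with $\phi$ and $G_K$. The separable closure $\efont$ of $\efont_K$ is dense in $\et$, and its Galois group is $H_K=\Gal(\Qpbar/K_\infty)$ (see \cite{Win83}). Let $\afont \subset \at$ be the completion of the maximal unramified extension of $\afont_K$.

If $L/K$ is finite, let $H_L=G_L \cap H_K$ and $\afont_L=\afont^{H_L}$. This is a completed ring of Laurent series in some $T_L$, over the integers of an unramified extension of $E$. We have $\afont/\varpi^M = \cup_L \afont_L/\varpi^M$. The $T^i$ with $0 \leq i<q^n$ form a basis of $\afont_L$ over $\phi^n(\afont_L)$, and of $\afont$ over $\phi^n(\afont)$.

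For $x=\sum_{i \geq 0} \varpi^i[x_i] \in \at$ and $M \geq 1$, put $v_M(x)=\min_{i<M} \val(x_i)$. This function on $\at/\varpi^M$ is $G_K$-invariant, and satisfies
\[ v_M(x+y) \geq \min(v_M(x),v_M(y)), \quad v_M(xy) \geq v_M(x)+v_M(y), \quad v_M(\phi(x))=q v_M(x). \]
For the resulting topology, $G_K$ acts continuously and $\afont$ is dense. We write $\bigO_M(e)$ for the set of $x$ with $v_M(x) \geq e$, or for an element of this set. We extend $v_M$ to finite free $\afont$-modules by choosing a basis. A given linear map then lowers $v_M$ by a bounded amount.

The letter $c$ denotes a constant that may change from line to line. It may depend on the lift and on fixed data such as $M$ and $L$, but never on $e$ or on the element being estimated.

\begin{lemm}\label{bounds}
Fix $M \geq 1$.
\begin{enumerate}
\item Let $\OO$ be the ring of integers of a finite unramified extension of $E$, and take $U \in \at$ with $0<\val(\overline{U})<\infty$. Then $|v_M(f(U)) - \mathrm{ord}_X(f) \cdot \val(\overline{U})| \leq c$ for all nonzero $f \in (\OO/\varpi^M)\dpar{X}$.
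\item Fix $L$ and $n$. If $x=\sum_{i<q^n} x_i T^i$ with $x_i \in \phi^n(\afont_L)$, then $v_M(x_i) \geq v_M(x)-c$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $U=[\overline{U}](1+\varpi y)$. The binomial formula gives $v_M(U^j) \geq j \val(\overline{U})-c$ for all $j \in \ZZ$, and hence the lower bound for $v_M(f(U))$. In particular, each element $z$ of $(\OO/\varpi)\dpar{\overline{U}}$ has a lift $f(U)$ with $v_M(f(U)) \geq \val(z)-c$. We call it a \emph{good lift}.

If $M=1$, the upper bound in (1) is clear, and (2) is the equivalence of norms on a finite dimensional space over a complete field. Both follow in general by induction on $M$: subtract good lifts of the reductions of $f(U)$, or of the $x_i$, and divide by $\varpi$.
\end{proof}

The derivation $x \mapsto x'=dx/dT$ extends to $\afont$ by \'etaleness, and so does the ring homomorphism
\[ x \mapsto x(T+Z) = \sum_{j \geq 0} \frac{x^{(j)}}{j!} Z^j \in \afont\dcroc{Z}. \]
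The chain rule holds for $\phi$ and for $g \in G_K$. For instance, $\phi(x)'=P' \phi(x')$ and $g(x)'=F_g' g(x')$. A series $\sum_j x_j Z^j$ is \emph{convergent modulo $\varpi^M$} if $v_M(x_j)/(j+1)$ is bounded below. Let $z_g=F_g-T$.

\begin{lemm}\label{taylor}
If $x \in \afont$ and $M \geq 1$, then $x(T+Z)$ is convergent modulo $\varpi^M$, and $g(x) \equiv x(T+z_g) \bmod \varpi^M$ for all $g \in G_K$ close enough to $1$.
\end{lemm}

\begin{proof}
We work modulo $\varpi^M$, and write $x=f(T_L)$ and $T=f_0(T_L)$ for some $L$. The series $Z=f_0(T_L+Y)-T$ in $Y$ is convergent, with invertible linear coefficient, so it has a convergent inverse $Y(Z)$. We have $x(T+Z)=f(T_L+Y(Z))$. If $g$ is close to $1$, then it fixes the coefficients of $f$ and $f_0$, and $g(T_L)-T_L$ is small, hence equal to $Y(z_g)$.
\end{proof}

Since $P \equiv T^q \bmod \varpi$, we have $P' \in \varpi^s \afont_K^\times$ for some integer $s \geq 1$.

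\begin{lemm}\label{eta}
There are $w \in \afont^\times$ and a continuous character $\eta : G_K \to \OO_E^\times$ such that
\[ \phi(w) P'=\varpi^s w \quad\text{and}\quad g(w) F_g'=\eta(g) w. \]
\end{lemm}

\begin{proof}
As $\efont$ is separably closed, the first equation has a solution in $\afont^\times$, which is unique up to $(\afont^\times)^{\phi=1}=\OO_E^\times$. Differentiating $g(P)=\phi(F_g)$ gives $F_g' g(P')=P'\phi(F_g')$, so that $g(w)F_g'$ is another solution.
\end{proof}

Neither $s$, nor $\eta$, nor the line $\OO_E \cdot w \, dT$ depends on the variable. The form $w\,dT$ is analogous to the canonical coordinates of ordinary Frobenius lifts in \cite{Moc96}. The reduction of $P'/\varpi^s$ is the normalized derivative used in \cite{Yua26}.

\section{The formal group of a lift}\label{fgsec}

Following the philosophy of \cite{Lub94}, we look for a formal group behind the commuting series $P$ and $F_g$. We center it at the generic point $T$, instead of at a fixed point. Let
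\[ \Log(Z) = w^{-1} \int_0^Z w(T+Y)\,dY \quad\text{and}\quad S(Y,Z)=\Log^{-1}(\Log(Y)+\Log(Z)). \]
These series have coefficients in $\afont_K[1/p]$, because $H_K$ acts on $w$ by scalars.

\begin{prop}\label{integral}
The group law $S(Y,Z)=Z+\sum_{j \geq 1} S_j(Z)Y^j$ has coefficients in $\afont_K$. For each $j \geq 1$, the series $S_j$ is convergent modulo $\varpi$, and $F_g^{(j)}/j! \equiv S_j(z_g) \bmod \varpi$ for $g$ close enough to $1$.
\end{prop}

\begin{proof}
Fix $M$, and take $g$ with $\eta(g) \equiv 1 \bmod \varpi^M$. We have
\[ \frac{\partial S}{\partial Y} = \frac{w(T+Y)}{w(T+S)} \quad\text{and}\quad F_g' \equiv \frac{w}{g(w)} \bmod \varpi^M. \]
Differentiate both equations $j-1$ times, and set $Y=0$ in the first one. We obtain one polynomial $\Psi_j$, with coefficients in $\ZZ$, such that
\begin{align*}
j! \, S_j(Z) &= \Psi_j\big( (w^{(i)})_i, (w^{(i)}(T+Z))_i, w(T+Z)^{-1} \big), \\
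F_g^{(j)} &\equiv \Psi_j\big( (w^{(i)})_i, (g(w^{(i)}))_i, g(w)^{-1} \big) \bmod \varpi^M.
\end{align*}
By lemma \ref{taylor}, the series $j!\,S_j \in \afont\dcroc{Z}$ is convergent modulo $\varpi^M$, and its value at $z_g$ is $F_g^{(j)}$ if $g$ is close to $1$.

Suppose that $j!\,S_j=\varpi^a f$ with $\overline{f} \neq 0$ and $a<\val_E(j!)$. Take $M=a+1$. Since $j!$ divides $F_g^{(j)}$, we get $\overline{f}(\overline{z}_g)=0$ for all $g$ close to $1$. The group $\Gamma_K$ is infinite and acts faithfully on $\efont_K$, so the nonzero $\overline{z}_g$ accumulate at $0$. This is impossible for the zeroes of a nonzero convergent series. Hence $S_j$ is integral, and the rest follows by taking $M=\val_E(j!)+1$.
\end{proof}

Let $\Pi_n(Z)=P_n(T+Z)-P_n$. It reduces to $Z^{q^n}$, and $\Pi_{a+b}=\Pi_b^{\phi^a} \circ \Pi_a$, where the exponent indicates the action on coefficients. The first equation of lemma \ref{eta} gives $\Log^\phi \circ \Pi_1=P' \cdot \Log$, so that $\Pi_n$ is a homomorphism $S \to S^{\phi^n}$.

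\begin{prop}\label{height}
The formal group $S$ has finite height $h$, and $sh=[E:\Qp]$. There is some $i \geq 1$ such that $\Pi_{hi}(Z)$ and $[q^i](Z)$ generate the same ideal of $\afont_K\dcroc{Z}$.
\end{prop}

\begin{proof}
We consider points in the maximal ideal of an algebraic closure of $\afont_K[1/p]$. The series $\Pi_n$ and $[p^j]$ have simple zeroes, because their derivatives are units times nonzero constants. Hence $\ker \Pi_n$ has order $q^n$. Recall that the valuations of the nonzero torsion points are bounded above. If $[p] \equiv 0 \bmod \varpi$, then $\val_E([p]z) \geq \val_E(z)+1$, so that some $[p^j]$ kills all the torsion. This is absurd, as $[p^j]$ has finitely many zeroes. The height $h$ is therefore finite, and
\[ \val_E([p]z) \geq \min(\val_E(z)+1,p^h\val_E(z)). \]

If $z \in \ker \Pi_{hi}$, then $\val_E(z) \geq q^{-hi}$, so that $\val_E([q^i]z) \geq 1$. Hence $[p^cq^i]z=0$, with $c$ independent of $i$. Let $\Lambda_0$ be the Tate module of $S$, and define $\Lambda_i \subset \Lambda_0[1/p]$ by $\Lambda_i/\Lambda_0=\ker \Pi_{hi}$. The lattices $q^i\Lambda_i$ are contained in $p^{-c}\Lambda_0$, with index $p^{ch}$. Two of them must coincide, say $\Lambda_{j+i}=q^{-i}\Lambda_j$.

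The isogeny $\Pi_{hj}$ identifies the torsion of $S^{\phi^{hj}}$ with $\Lambda_0[1/p]/\Lambda_j$. It follows that the images of $\Pi_{hi}$ and $[q^i]$ under $\phi^{hj}$ have the same zeroes, hence the same Weierstrass polynomial. The same is then true of $\Pi_{hi}$ and $[q^i]$. Comparing linear terms gives $shi=\val_E(q^i)=i[E:\Qp]$.
\end{proof}

\begin{theo}\label{liegp}
The group $\Gamma_K$ is a $p$-adic Lie group of dimension $h$.
\end{theo}

\begin{proof}
We work modulo $\varpi$, and let $\nu(g)=\val(z_g)$. Taylor's formula reads $z_{gg'}=z_{g'}+\sum_{j \geq 1} (F_{g'}^{(j)}/j!) z_g^j$, and its coefficients are in $k_K\dcroc{\pi}$. Fix $N$, and let $S_{<N}$ be the part of $S$ of total degree $<N$. By proposition \ref{integral}, for $g,g'$ close to $1$ we have
\[ \val(z_{gg'}-S_{<N}(z_g,z_{g'})) \geq N\min(\nu(g),\nu(g'))-c. \]
Since $S$ is commutative, $\nu([g,g'])$ satisfies the same lower bound. If $uZ^{p^h}$ is the leading term of $[p]$, then taking $N>p^h$ also gives $\nu(g^p)=p^h\nu(g)+\val(u)$ for $g$ close to $1$.

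Let $\Gamma(i)$ be the open normal subgroup defined by $\nu(g)+\val(u)/(p^h-1) \geq p^{hi}$. Taking $N>p^{2h}$, we see that for $i \gg 0$ we have $[\Gamma(i),\Gamma(i)] \subset \Gamma(i+2)$, and that $g \mapsto g^p$ induces an injective homomorphism
\[ \Gamma(i)/\Gamma(i+1) \to \Gamma(i+1)/\Gamma(i+2). \]
Hence $[\Gamma(i):\Gamma(i+1)]=p^{d_i}$, where $d_i$ is nondecreasing.

By \S 3.3 of \cite{Win83}, the group $\Gamma_x=\{g : \nu(g) \geq x+1\}$ is the upper ramification group of index $\int_0^x dy/[\Gamma_K:\Gamma_y]$, and this index tends to infinity with $x$. Let $u_i$ be the index that corresponds to $\Gamma(i)$. Up to a constant factor, $u_{i+1}-u_i$ lies between $p^{hi}/[\Gamma_K:\Gamma(i+1)]$ and $p^{hi}/[\Gamma_K:\Gamma(i)]$. As $u_i \to \infty$, we must have $d_i \leq h$, so $d_i$ is eventually equal to some $d$ with $1 \leq d \leq h$. The above injections are then bijections. For $i \gg 0$, the group $\Gamma(i)$ is thus uniform, and hence a Lie group of dimension $d$ (see \cite{DDMS}). Finally, Sen's theorem \cite{Sen72} says that $u_i=e_K i+\bigO(1)$, where $e_K$ is the ramification index of $K$. This excludes $d<h$.
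\end{proof}

From now on, we fix $i$ as in proposition \ref{height}, and we set
\[ n=hi, \quad \Phi=\phi^n, \quad Q=q^n, \quad p^m=q^i. \]
We have $P_n' \in p^m\afont_K^\times$. Consider the following free $\afont$-module of rank $Q$:
\[ B=\afont\dcroc{Z}/\Pi_n(Z)=\afont\dcroc{Z}/[p^m](Z). \]
The map $x \otimes y \mapsto x \cdot y(T+Z)$ identifies $\afont \otimes_{\Phi(\afont)} \afont$ with $B$, and we let $G_K$ act on it diagonally. The formulas $x \mapsto x(T+Y)$ for $x \in \afont$, and $Z \mapsto S(Y,Z)-Y$, define a ring homomorphism that sends $x(T+Z)$ to $x(T+S(Y,Z))$. It sends $\Pi_n(Z)$ to $\Pi_n(S(Y,Z))-\Pi_n(Y)$, which is divisible by $\Pi_n(Z)$. It therefore induces a map $\Delta : B \to B\dcroc{Y}$.

If $E'/E$ is finite, with maximal unramified subextension $E_1$, we let $\afont'=\afont \otimes_{\OO_{E_1}} \OO_{E'}$ and $B'=B \otimes_{\afont} \afont'$. We extend $\Delta$, and the action of a small enough open subgroup of $G_K$, by $\OO_{E'}$-linearity.

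\begin{prop}\label{constant}
For a suitable $E'$, the $\afont$-module $B'$ has a basis whose elements are fixed by $\Delta$ and by an open subgroup of $G_K$.
\end{prop}

\begin{proof}
We first show that the zeroes of $\Pi_n$ belong to some $\afont'$. Let $R$ be the ring of integers of the extension of $\afont[1/p]$ that they generate. Its residue field is some $\efont^{1/p^j}$, whose largest perfect subfield is $\overline{k}_K$, the residue field of $\widehat{E^{\mathrm{unr}}}$. In this situation, Epp's theorem (\cite{Epp73}, or tag 09F9 of the Stacks project) says that the ramification index of $R$ over the constants becomes $1$ after a finite extension of $\widehat{E^{\mathrm{unr}}}$. We can thus enlarge $R$ so that it contains some $\afont'$, and so that a uniformizer $\varpi'$ of $E'$ is a uniformizer of $R$.

The Taylor homomorphism extends uniquely to $R[1/p] \to R[1/p]\dcroc{Y}$. Since $B[1/p]$ is \'etale over $\afont[1/p]$, it is compatible with $\Delta$, so it sends a zero $z$ of $\Pi_n$ to $S(Y,z)-Y \in R\dcroc{Y}$. It therefore maps an order of $R$ into $R\dcroc{Y}$. The image of $R$ is then a subring with bounded denominators, so it lies in $R\dcroc{Y}$. In particular, $d/dT$ preserves $R$. As it kills $\varpi'$, it induces a derivation of $\efont^{1/p^j}$ that sends $\pi$ to $1$. Hence $j=0$ and $R=\afont'$.

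Evaluation at the zeroes now makes $B'$ a lattice in $(\afont')^Q$. The idempotents of $B'[1/p]$ are fixed by $\Delta$, and by some $G_L$, since their stabilizer is closed of finite index. Hence $\Delta$ and $G_L$ act coordinatewise. Let $\OO'$ be the ring generated by $\OO_{E'}$ and $W(k_L)$, and let $D_j=B'+(\varpi')^j(\afont')^Q$. Suppose that $D_j$ has an $\afont'$-basis in $(\OO')^Q$, as is the case for $j=0$. The subspace $D_{j+1}/\varpi'D_j$ of $D_j/\varpi'D_j=\efont^Q$ is stable under $G_L$, so its reduced echelon basis has entries in $\efont^{G_L}=k_L$. Hence $D_{j+1}$ also has a basis in $(\OO')^Q$. For $j \gg 0$ we get an $\afont'$-basis of $B'$ that is fixed by $\Delta$ and $G_L$. It remains to multiply it by a basis of $\OO_{E'}$ over $\OO_{E_1}$.
\end{proof}

\section{Almost invariant elements}\label{almsec}

In this section, we show that an element of $\at$ that is almost fixed by $G_L$ is almost in $\Phi(\afont_{L'})$, for an $L'$ that does not depend on the element. The idea is to use the cyclotomic extension first, and then to transfer the result to $K_\infty$. We fix $M \geq 1$ and a finite extension $L/K$.

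Let $H=\Gal(\Qpbar/L(\mu_{p^\infty}))$. Let $\afont_L^{\cyc} \subset \at^H$ be the ring of the usual cyclotomic $(\phi,\Gamma)$-modules, with scalars extended from $W(k_K)$ to $\OO_E$, and let $\efont_L^{\cyc}$ be its residue field. It is stable under $\phi$ and $G_L$, and it is a completed ring of Laurent series in some $U$ over some $\OO$ as in lemma \ref{bounds}.

We use the following result of \cite{CC98}. There are a $G_L$-equivariant projector $\mathrm{pr} : \et^H \to \efont_L^{\cyc}$ and an element $\gamma \in G_L$ such that
\begin{equation}\label{tatesen}
\val(\mathrm{pr}(x)) \geq \val(x)-c, \quad\text{and}\quad \val(x) \geq \val(\gamma(x)-x)-c \ \text{ if } \mathrm{pr}(x)=0.
\end{equation}
These are the Tate-Sen conditions (TS2) and (TS3) of proposition 4.2.1 of \cite{BC08}, reduced modulo $p$ and conjugated by a power of Frobenius.

\begin{lemm}\label{cyclo}
If $x \in \at$ satisfies $g(x)-x \in \bigO_M(e)$ for all $g \in G_L$, then $x \in \afont_L^{\cyc}+\bigO_M(e-c)$.
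\end{lemm}

\begin{proof}
The separable closure of $\efont_L^{\cyc}$ is dense in $\et$. After changing $x$ by $\bigO_M(e)$, we can therefore assume that it is fixed by an open normal subgroup $H'$ of $H$. Take $\alpha \in \at^{H'}$ with $\mathrm{Tr}_{H/H'}(\alpha)=1$. Replacing $\alpha$ by $\phi^{-j}(\alpha)$ with $j \gg 0$, we get $v_M(\alpha) \geq -1$. Then $\mathrm{Tr}_{H/H'}(\alpha x)=x+\bigO_M(e-1)$, so we can assume that $x \in \at^H$.

We prove by induction on $M$ that if $x \in \at^H$ and $(\gamma-1)x \in \afont_L^{\cyc}+\bigO_M(e)$, then $x \in \afont_L^{\cyc}+\bigO_M(e-c)$. For $M=1$, apply (\ref{tatesen}) to $(1-\mathrm{pr})\overline{x}$. In general, the case $M=1$ lets us write $x=y+[r]+\varpi x_1$, with $y \in \afont_L^{\cyc}$, $x_1 \in \at^H$ and $\val(r) \geq e-c$. Then $\varpi(\gamma-1)x_1=y_1+\bigO_M(e-c)$ with $y_1 \in \afont_L^{\cyc}$, and this forces $\val(\overline{y}_1) \geq e-c$. Subtracting a good lift of $\overline{y}_1$, we can assume that $\varpi$ divides $y_1$. Hence $(\gamma-1)x_1 \in \afont_L^{\cyc}+\bigO_{M-1}(e-c)$, and the induction hypothesis applies to $x_1$.
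\end{proof}

\begin{prop}\label{transfer}
There is a finite extension $L'/L$, depending only on $M$ and $L$, such that if $x \in \at$ satisfies $g(x)-x \in \bigO_M(e)$ for all $g \in G_L$, then $x \in \Phi(\afont_{L'})+\bigO_M(e-c)$.
\end{prop}

\begin{proof}
Let $c_1>0$ be a constant that works in lemma \ref{cyclo}. If $U' \in \at$ and $v_M(U'/U-1)>0$, then $v_M((U'/U)^j-1) \geq v_M(U'/U-1)$ for all $j \in \ZZ$. By lemma \ref{bounds}, if $U'$ is close enough to $U$, then
\begin{equation}\label{close}
v_M(f(U')-f(U)) \geq v_M(f(U))+c_1Q \quad\text{for all } f \in (\OO/\varpi^M)\dpar{X}.
\end{equation}
Since $\Phi(\afont)$ is dense in $\at/\varpi^M$, we can choose such a $U'$ in some $\Phi(\afont_{L'})$ that contains $\OO$.

For each $j \geq 0$, apply lemma \ref{cyclo} to $\Phi^{-j}(x)$. We get $y_j \in \afont_L^{\cyc}$ such that
\[ v_M(x-\Phi^j(y_j)) \geq e-c_1Q^j, \]
and we can take $y_j=0$ for $j \gg 0$. Write $y_j-\Phi(y_{j+1})=f_j(U)$. Then $y_0=\sum_j \Phi^j(f_j(U))$ and $v_M(f_j(U)) \geq e/Q^j-c_1Q$. By (\ref{close}), the element $y=\sum_j \Phi^j(f_j(U'))$ of $\Phi(\afont_{L'})$ satisfies $v_M(y-y_0) \geq e$. Hence $v_M(x-y) \geq e-c_1$.
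\end{proof}

Define $\delta : \afont \to B$ by $\delta(x)=x(T+Z)-x$. This map is $G_K$-equivariant and $\Phi(\afont)$-linear. We have $\delta(1)=0$, and $1,\delta(T),\dots,\delta(T^{Q-1})$ is a basis of $B$. By lemma \ref{bounds}, for $x \in \afont_L$ we therefore have
\begin{equation}\label{delta}
\begin{split}
x \in \Phi(\afont_L)+\bigO_M(e) &\implies v_M(\delta(x)) \geq e-c, \\
v_M(\delta(x)) \geq e &\implies x \in \Phi(\afont_L)+\bigO_M(e-c).
\end{split}
\end{equation}

\begin{prop}\label{key}
If $x \in \afont_L$ satisfies $g(x)-x \in \Phi(\afont_L)+\bigO_M(e)$ for all $g \in G_L$, then $v_M(p^m\delta(x)) \geq e-c$.
\end{prop}

\begin{proof}
Let $(b_j)$ be the basis of proposition \ref{constant}. We can enlarge $L$ so that $G_L$ fixes the $b_j$, and so that the coordinates of $\delta(T),\dots,\delta(T^{Q-1})$ belong to $\afont_L$ modulo $\varpi^M$. Working modulo $\varpi^M$, write
\[ u(Z)=\delta(x)=\textstyle\sum_j x_jb_j \quad\text{with } x_j \in \afont_L. \]
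We have $\delta(g(x)-x)=\sum_j (g(x_j)-x_j)b_j$, so that $g(x_j)-x_j \in \bigO_M(e-c)$ by (\ref{delta}). Proposition \ref{transfer}, and (\ref{delta}) for $L'$, now give $v_M(\delta(x_j)) \geq e-c$.

We compute $\Delta(u)$ in two ways. It is equal to $x(T+S(Y,Z))-x(T+Y)=u(S(Y,Z))-u(Y)$, and also to $\sum_j x_j(T+Y)b_j$. Modulo $\Pi_n(Y)$ and $\Pi_n(Z)$, we get
\[ u(S(Y,Z))-u(Y)-u(Z)=\textstyle\sum_j \delta(x_j)(Y) \cdot b_j \in \bigO_M(e-c). \]
This estimate holds in $B \otimes_\afont B$, which is a direct summand of $B \otimes_\afont B'$. Substitute $Y=[a](Z)$, and sum over $1 \leq a \leq p^m-1$. The result is that $u([p^m](Z))-p^mu(Z) \in \bigO_M(e-c)$ in $B$. Since $[p^m](Z)=0$ in $B$ and $u(0)=0$, we are done.
\end{proof}

\section{Overconvergence}\label{ocsec}

This section is devoted to theorem A, of which the following is a more precise form.

\begin{theo}\label{surconv}
There are a variable $T_\infty \in \afont_K$ and an integer $C \geq 1$ such that
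\[ T_\infty=[\pi] \cdot \Big(1+\sum_{i \geq 1} \varpi^i[x_i]\Big) \quad\text{with } \val(x_i) \geq -Ci. \]
The elements $\phi(T_\infty)$ and $g(T_\infty)$ are all of the form $\sum_{i \geq 0} \varpi^i f_i(T_\infty)$ with $f_i \in X^{-qCi}\OO_E\dcroc{X}$.
\end{theo}

We take $M=\val_E(p^m)+1$, and start with the linearized problem.

\begin{prop}\label{linear}
There is an integer $c_0 \geq 0$ with the following property. Suppose that $\xi \in \at$ and $e \leq 0$ satisfy
\begin{enumerate}
\item $g(\xi)-F_g'\xi \in \afont_K+\bigO_M(e)$ for all $g \in G_K$,
\item $\Phi(\xi)-P_n'\xi \in \afont_K+\bigO_M(Qe)$.
\end{enumerate}
Then there is $y \in \efont_K$ such that $\val(\overline{\xi}-y) \geq e-c_0$.
\end{prop}

\begin{proof}
We can assume that $\overline{\xi} \notin \efont_K$. Nothing changes if we add an element of $\afont_K$ to $\xi$. As $\efont_K$ is locally compact, we can thus assume that $b=\val(\overline{\xi})$ is the maximum of the $\val(\overline{\xi}-y)$ for $y \in \efont_K$. Let $e_1=\min(Qe,b)$.

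Since $P_n' \in \varpi^{M-1}\afont_K^\times$, the product $P_n'\xi$ modulo $\varpi^M$ depends only on $\overline{\xi}$, and $v_M(P_n'\xi) \geq b-c$. By (2), there is therefore $x \in \afont_K$ such that
\[ \Phi(\xi)=x+\bigO_M(e_1-c). \]
Choose $L$ such that, modulo $\varpi^M$, we have $w \in \afont_L$ and $\eta=1$ on $G_L$. If $g \in G_L$, then
\[ g(w\xi)-w\xi \equiv g(w)(g(\xi)-F_g'\xi) \in \afont_L+\bigO_M(e-c). \]
Applying $\Phi$, we find that $(g-1)(\Phi(w)x) \in \Phi(\afont_L)+\bigO_M(e_1-c)$. Proposition \ref{key} gives $v_M(p^m\Phi(w)\delta(x)) \geq e_1-c$, and hence $v_1(\delta(x)) \geq e_1-c$ by the choice of $M$. By (\ref{delta}) for $K$, modulo $\varpi$, there is $y \in \efont_K$ with $\val(\overline{x}-y^Q) \geq e_1-c$. Therefore
\[ Qb \geq \val(\overline{\xi}^{\,Q}-y^Q) \geq \min(Qe,b)-c. \]
Either $b \geq e-c/Q$, or $b \geq -c/(Q-1)$. As $e \leq 0$, this proves the proposition.
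\end{proof}

A \emph{gauge} is a function $\beta : \ZZ_{\geq 0} \to \ZZ_{\geq 0}$ such that $\beta(i)+\beta(j) \leq \beta(i+j)$. Let $R_\beta$ be the set of $\sum_i \varpi^i[y_i] \in \at$ with $\val(y_i) \geq -\beta(i)$. It is the closure of $\sum_i \varpi^i[\pi]^{-\beta(i)}\at^+$ for the weak topology, where $\at^+=\OO_E \otimes_{W(k_K)} W(\et^+)$. It is thus a $G_K$-stable ring, in which the elements congruent to $1$ modulo $\varpi\at$ are units, and $\phi(R_\beta)=R_{q\beta}$. Below, ``Laurent series'' means an element of the $p$-adic completion of $\OO_E\dcroc{X}[1/X]$.

\begin{lemm}\label{expand}
Let $t \in [\pi]R_\beta^\times$ be a lift of $\pi$, and take $x \in R_\beta$ and $k \leq \infty$. If $x \equiv f(t) \bmod \varpi^k$ for a Laurent series $f$, then $f$ is congruent modulo $\varpi^k$ to a series $f^*=\sum_{i<k} \varpi^if_i$ with $f_i \in X^{-\beta(i)}\OO_E\dcroc{X}$, and $f^*(t) \in R_\beta$.
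\end{lemm}

\begin{proof}
For any $f_i$ of this form, $\varpi^if_i(t) \in R_\beta$. If $f_0,\dots,f_{i-1}$ have been found and $i<k$, then $x-\sum_{j<i} \varpi^jf_j(t)$ belongs to $R_\beta \cap \varpi^i\at$. Its quotient by $\varpi^i$ reduces to an element of $k_K\dpar{\pi}$ of valuation $\geq -\beta(i)$, which we lift to get $f_i$.
\end{proof}

\begin{proof}[Proof of theorem \ref{surconv}]
Choose an integer $C_0 \geq 0$ such that for $1 \leq i \leq M$, the $i$-th Teichm\"uller coefficient of $T/[\pi]$ has valuation $\geq -C_0i$. Let $C=2MC_0+c_0+1$, and put
\[ a_i=C_0i \ \text{ if } 1 \leq i \leq M, \qquad a_i=C(i-M) \ \text{ if } i>M. \]
Starting with $T_{M+1}=T$, we construct variables $T_k$ such that $T_{k+1} \equiv T_k \bmod \varpi^k$ and
\[ T_k=t+\varpi^k\xi, \quad\text{where } \xi \in \at, \quad t=[\pi]\Big(1+\sum_{1 \leq i<k} \varpi^i[x_i]\Big) \quad\text{and } \val(x_i) \geq -a_i. \]

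Suppose that $T_k$ is given. Let $\beta(j)$ be the maximum of the sums $a_{i_1}+\cdots+a_{i_r}$, where $1 \leq i_l<k$ and $i_1+\cdots+i_r \leq j$. This is a gauge, and $t \in [\pi]R_\beta^\times$. We claim that
\begin{equation}\label{count}
\beta(k+M-1) \leq C(k-M-1)+2MC_0=a_k-c_0-1.
\end{equation}
If no $i_l$ exceeds $M$, the sum is at most $C_0(k+M-1)$. If exactly one does, then it is at most $k-1$, and the sum is at most $C(k-1-M)+C_0M$. If two or more do, the sum is at most $C(k+M-1-2M)$. This proves (\ref{count}). Let $e=-\beta(k+M-1)$.

Take $g \in G_K$, and write $g(T_k)=f(T_k)$ with $f$ a Laurent series. We have $g(t) \in R_\beta$ and $g(t) \equiv f(t) \bmod \varpi^k$. By lemma \ref{expand}, $f=f^*+\varpi^kf^{**}$ with $f^*(t) \in R_\beta$. Since $k \geq M$, expanding $f(t+\varpi^k\xi)$ to first order gives
\[ g(\xi)-f'(T_k)\xi \equiv f^{**}(T_k)+\varpi^{-k}(f^*(t)-g(t)) \bmod \varpi^M. \]
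On the right, the first term is in $\afont_K$. The second one is in $\bigO_M(e)$, because $f^*(t)-g(t) \in R_\beta \cap \varpi^k\at$. Moreover $f'(T_k) \equiv F_g' \bmod \varpi^M$, because $T_k \equiv T \bmod \varpi^M$. Hence $\xi$ satisfies condition (1) of proposition \ref{linear}. The same computation, with $\Phi$ in place of $g$ and $Q\beta$ in place of $\beta$, shows that it satisfies condition (2).

There is therefore $y \in \afont_K$ with $\val(\overline{\xi}-\overline{y}) \geq e-c_0$, and $e-c_0 \geq 1-a_k$ by (\ref{count}). We take $T_{k+1}=T_k-\varpi^ky$ and $x_k=(\overline{\xi}-\overline{y})/\pi$.

The $T_k$ converge $p$-adically to a variable $T_\infty$ of the required form. The last assertion is lemma \ref{expand}, with $t=T_\infty$, $k=\infty$ and $\beta(i)=qCi$.
\end{proof}

\begin{rema}
The exact exponent $m$ in proposition \ref{key} is essential. If one tries to make a $(\phi,\Gamma)$-module overconvergent by the same method, condition (2) involves $\Phi(\xi)-\xi$, and nothing makes up for the factor $p^m$. This agrees with the counterexamples of \cite{FX13}.
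\end{rema}

\section{The weights of a lift}\label{wtsec}

We now prove theorem B. We replace $T$ by $T_\infty$, and we let $\lie$ be the Lie algebra of $\Gamma_K$, which has dimension $h$ by theorem \ref{liegp}. Let $L$ be a finite extension of $K$ that contains the conjugates of $E$. If $\chi$ is an $E$-valued character and $\tau \in \Emb(E,\Qpbar)$, let $k_\tau(\chi)$ be the Sen weight of $\tau \circ \chi$. It depends only on the restriction of $\chi$ to inertia.

For a compact interval $I \subset (0,\infty)$, let $\bt^I$ be the completion of $\at^+[1/p,1/[\pi]]$ for the valuations $\sum \varpi^i[y_i] \mapsto \inf_i (i+r\val(y_i))$, with $r \in I$. If $I \subset (0,1/C)$, then $T/[\pi]-1$ has positive valuation. The ring $\cR^I$ of functions on the annulus $\val_E(T) \in I$ then embeds isometrically in $\bt^I$. In the limit, the Robba ring $\cR$ in $T$ embeds in the extended Robba ring $\widetilde{\cR}=\cup_r \varprojlim_{I \subset (0,r]} \bt^I$.

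For $I$ close to $0$, the ring $\cR^I$ is stable under $\Gamma_K$. The operator norm of $g-1$ on it is at most the norm of $g(T)/T-1$, which tends to $0$ as $g \to 1$. The action is hence locally analytic, and each $x \in \lie$ acts on $\cR$ by a vector field $\nabla_x=\nabla_x(T) \cdot d/dT$ that commutes with $\phi$. The map $x \mapsto \nabla_x$ is injective, since $\Gamma_K$ acts faithfully.

\begin{lemm}\label{periods}
We have $w \in \widetilde{\cR}^\times$. The elements $t_x=w \cdot \nabla_x(T)$ satisfy $\phi(t_x)=\varpi^st_x$ and $g(t_x)=\eta(g)t_{\mathrm{Ad}(g)x}$.
\end{lemm}

\begin{proof}
Let $w_1=w/[\overline{w}]$. Since $P'/\varpi^s$ is overconvergent, $\phi(w_1)=uw_1$ with $\overline{u}=1$ and $u \in R_\beta$ for some linear gauge $\beta$. If $w_1 \equiv y+\varpi^i[z] \bmod \varpi^{i+1}$ with $y \in R_\beta$, this equation gives $\val(z^q-z) \geq -q\beta(i)$, so that $\val(z) \geq -\beta(i)$. By induction, $w_1 \in R_\beta^\times$. The two formulas follow from lemma \ref{eta} and the chain rule.
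\end{proof}

We use the Fargues-Fontaine curve $X$ of $\et$ and $\Qp$, its point $\infty$, and its connected \'etale cover $X_E=X \otimes_{\Qp} E$. We need the following results from chapters 8, 10 and 11 of \cite{FF18}.
\begin{itemize}
\item Semistable bundles of a given slope form an abelian category, equivalent to a category of isoclinic isocrystals over $\overline{k}_K$. Those of slope $0$ are trivial.
\item We have $H^0(X_E,\OO(s))=\widetilde{\cR}^{\phi=\varpi^s}$, and a nonzero section has $s$ zeroes, counted with multiplicity.
\item The only closed point of $X$ with a finite Galois orbit is $\infty$.
\end{itemize}

The points of $X_E$ above $\infty$ are the $\infty_\tau$, for $\tau \in \Emb(E,\Qpbar)$. Each of them is given by continuous $G_L$-equivariant maps $\theta_\tau : \bt^I \to \Cp$ that extend $\tau$, where $I$ can be taken arbitrarily close to $0$. We fix such a map and let $y_\tau=\theta_\tau(T)$.

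Let $\cM$ be the direct image of $\OO(s)$ on $X$. It is semistable of slope $s/[E:\Qp]=1/h$. The $t_x$ define a map $\lie \otimes \OO_X \to \cM$, which is equivariant once the action on $\cM$ is twisted by $\eta^{-1}$. Let $\cN$ be the saturation of its image, and let
\[ F=\{a \in E : a\cN \subset \cN\}. \]
This is a subfield of $E$, and $\cN$ is the direct image of a bundle on $X_F$.

Let $\Theta \in \Cp \otimes \lie$ be the Sen operator. It is nonzero and Galois invariant, and it kills the locally analytic vectors of $\Cp^{H_L}$ (th\'eor\`eme 1.9 and remarque 1.10 of \cite{BC16}). The $y_\tau$ are such vectors, so $\Theta$ maps to $0$ in the fiber $\cM_\infty=\oplus_\tau \OO(s)_{\infty_\tau}$.

\begin{prop}\label{modif}
The bundle $\cN$ is stable, of rank $h$ and degree $1$, and $[F:\Qp]$ divides $h$. If $a \in E$ and $a\cN \cap \cN \neq 0$, then $a \in F$. The untwisted action of inertia preserves $\cN$, and $\eta$ maps inertia into $F$. For the twisted action, there is an exact sequence
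\begin{equation}\label{fourterm}
0 \to \Cp\Theta \to \Cp \otimes \lie \to \cN_\infty \to \Cp\Theta(-1) \to 0.
\end{equation}
\end{prop}

\begin{proof}
The bundle $\cN$ has rank $r \leq h$ and degree $\leq r/h$. Its slopes are $\geq 0$, since it is generically generated by its sections. If its degree were $0$, it would be trivial. As $\lie$ injects into $H^0(\cN)$, we would then have $\cN=\lie \otimes \OO_X$, and $\Theta$ would not map to $0$ in $\cM_\infty$. Hence $r=h$ and the degree is $1$. Therefore $\cN$ is semistable of slope $1/h$, and a simple object of the corresponding abelian category. This gives the assertions about $F$ and $a$.

The bundle $\cN$ comes from a subisocrystal of the isocrystal of $\cM$, so it is preserved by the untwisted action of inertia. It is also preserved by the twisted action, and hence by $\eta(g)$ for $g$ in inertia. Finally, $\lie \otimes \OO_X \to \cN$ is injective, with a cokernel $\mathcal{Q}$ of length $1$. The kernel on the fibers at $\infty$ contains $\Theta$, so $\mathcal{Q}$ is supported at $\infty$, and this kernel is $\mathrm{Tor}_1(\mathcal{Q},\Cp)=\mathcal{Q}(1)$.
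\end{proof}

Let $W$ be the $E$-span of the $\nabla_x$. The next lemma is Lie's classical theorem.

\begin{lemm}\label{sophus}
The Lie algebra $W$ has dimension $1$, or is nonabelian of dimension $2$, or is a form of $\mathfrak{sl}_2$.
\end{lemm}

\begin{proof}
Extend scalars, and expand the vector fields at a point where one of them is nonzero. The bracket of two fields that vanish to orders $i \neq j$ vanishes to order $i+j-1$. The orders that occur are therefore $0,\dots,r-1$, where $r=\dim W$, and $2r-4 \leq r-1$. The same formula shows that $W$ is nonabelian if $r=2$ and perfect if $r=3$.
\end{proof}

\begin{proof}[Proof of theorem B]
Suppose first that $\dim W \leq 2$. Take $x_0 \neq 0$ in $\lie$ if $\dim W=1$, and in $[\lie,\lie]$ if $\dim W=2$. The line $E\nabla_{x_0}$ is Galois stable, so $t=t_{x_0}$ satisfies $g(t)=\chi(g)t$ for a character $\chi$. The divisor of $t$ is Galois stable, so it is supported on the $\infty_\tau$, and the order of $t$ at $\infty_\tau$ is $k_\tau(\chi)$. These weights are thus integers $\geq 0$ whose sum is $s$. By proposition \ref{modif}, $\chi$ maps inertia into $F$, so $k_\tau(\chi)$ depends only on $\tau|_F$. At least $[E:F]$ of the weights are then nonzero, and $[E:F] \geq [E:\Qp]/h=s$. It follows that $[F:\Qp]=h$, and that the zeroes of $t$ are simple and are the $\infty_\tau$ with $\tau$ above a single embedding $\sigma_0$ of $F$.

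Let $f_0=\nabla_{x_0}(T)$. If $\dim W=2$, there is $f_1 \in \cR$ with $f_1f_0'-f_0f_1'=f_0$. At a simple zero of $f_0$, the function $f_1$ would vanish, and the left side would vanish twice. All the zeroes of $f_0$ are therefore multiple, and so are those of $t=wf_0$, a contradiction.

Hence $\dim W=1$. The algebra $\lie$ is abelian, so $\chi=\eta$ on an open subgroup, and $\eta$ has the weights given in (1). Write $t_x=\ell(x)t$. By proposition \ref{modif}, $\ell$ takes its values in $F$, so it is an isomorphism $\lie \to F$. The character $\exp \circ \ell \circ \log$ embeds a small open subgroup of $\Gamma_K$ in $\OO_F^\times$, and its weight at $\tau$ is $(\tau \circ \ell)(\Theta)$. Since $\Theta$ maps to $0$ in $\cM_\infty$, we have $(\tau \circ \ell)(\Theta) \cdot \theta_\tau(t)=0$. This weight is thus $0$ unless $\tau|_F=\sigma_0$, and (1) holds.

Suppose now that $\dim W=3$. Every nonzero ideal of $\lie$ spans $W$. Hence $\lie$ has no nonzero solvable ideal, and no pair of commuting nonzero ideals, so it is simple. Let $F_0$ be its centroid. As $W$ is an absolutely simple factor of $E \otimes \lie$, there is an embedding $F_0 \subset E$ such that $W=E \otimes_{F_0} \lie$. Therefore $\lie=\mathfrak{sl}_1(D)$ for a quaternion algebra $D$ over $F_0$, and $h=3[F_0:\Qp]$. The map $x \mapsto t_x$ is $F_0$-linear, so $F_0 \subset F$ and $[F:F_0]$ divides $3$.

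Fix an embedding $\iota$ of $F_0$. For each embedding $\sigma$ of $F$ above $\iota$, choose $\tau$ above $\sigma$ and let $k_\sigma=k_\tau(\eta)$. The $\iota$-part of $\Cp \otimes \lie$ is $\Cp \otimes_{\tau,E} W$. The kernel of its map to the line $\OO(s)_{\infty_\tau}$ consists of the fields that vanish at $y_\tau$. This kernel is solvable and of codimension $\leq 1$, so it is a $G_L$-stable Borel subalgebra. The quotient has weight $-k_\sigma$. By the Killing form, the weights of the $\iota$-part of $\Cp \otimes \lie$ are $-k_\sigma,0,k_\sigma$. In particular, there is $a$ such that $k_\sigma=\pm a$ for all $\sigma$ above $\iota$.

On the other hand, the weights of the $\iota$-part of $\cN_\infty$ are the $-k_\sigma$, each repeated $3/[F:F_0]$ times. The sequence (\ref{fourterm}) is $F_0$-linear, and $F_0$ acts on its two ends through one embedding $\iota_0$. If $\iota \neq \iota_0$, the $-k_\sigma$ are therefore $-a,0,a$, which forces $a=0$. If $\iota=\iota_0$, they are $-a,-1,a$, which forces $a=\pm 1$. The $k_\sigma$ above $\iota_0$ are then $1,1,-1$. As they are not all equal, $[F:F_0]=3$ and $[F:\Qp]=h$.

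We show that $D$ is not split. The bundle $\cN$ comes from a line bundle of degree $1$ on $X_F$. Its pullback to $X_E$ has degree $[E:F]=s$ and maps nontrivially, hence isomorphically, to $\OO(s)$. Each nonzero $t_x$ therefore has simple zeroes on $X_E$. If $x_+,x_0,x_-$ were a standard basis of $\lie=\mathfrak{sl}_2(F_0)$, the identity $t_xt_{[y,z]}+t_yt_{[z,x]}+t_zt_{[x,y]}=0$, which holds for vector fields in one variable, would give $t_{x_0}^2=-4t_{x_+}t_{x_-}$. The sections $t_{x_+}$ and $t_{x_-}$ would have the same divisor, so they would be proportional over $E$. This contradicts $\dim W=3$, and (2) holds.

In both cases, all the weights of $\eta$ are integers. By Tate's theorem (appendix to chapter III of \cite{Ser68}), $\eta$ agrees on an open subgroup of inertia with a product of integer powers of conjugates of a Lubin-Tate character. Its conjugates are therefore de Rham.
\end{proof}

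\begin{exem}\label{anticyc}
For the lift given by a Lubin-Tate group, $w$ is a constant multiple of the derivative of the logarithm, and $\eta$ agrees with the Lubin-Tate character on inertia. For any lift of the anticyclotomic extension of $\mathbf{Q}_{p^2}$, such as the one of \cite{Wei26}, we have $h=1$ and $F=\Qp$. Then $\eta$ agrees with the cyclotomic character on an open subgroup of inertia, so it does not factor through $\Gamma_K$.
\end{exem}

\begin{coro}
If $\Gamma_K$ is not a $p$-adic Lie group, or if its Lie algebra is solvable and not abelian, then there is no lift for any $E$.
\end{coro}

This applies to the totally ramified extensions of the form $K(\mu_{p^\infty},\varpi_K^{1/p^\infty})/K$, for all $K$ and $p$, as expected in \cite{Yua26}.

\end{document}
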